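\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rflow}{\textsc{Maximum Robust Flow}}
\newcommand{\irflow}{\textsc{Integral Maximum Robust Flow}}
\newcommand{\gap}{\textsc{Gap}}
\newcommand{\robustval}{\operatorname{val_r}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\op}{\operatorname{op}}

\title{Approximating a Robust Flow is PSPACE-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the {\rflow} problem, flow is sent along the paths of a network, after which an adversary deletes $k$ arcs. The aim is to maximize the flow that is certain to survive. Disser and Matuschke showed that the problem is $\NP$-hard when $k$ is part of the input, and they asked whether it can be approximated within a constant factor. Matuschke later proved that the exact problem is $\mathrm{P}^{\NP[\log]}$-hard.

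We show that approximating the optimal value is $\PSPACE$-complete for every factor between $1+k^{-O(1)}$ and $\Omega(\sqrt{k}/\log k)$, even if only two capacity values occur. The hardness carries over to randomized network interdiction and to integral flows. The construction also yields, without any complexity assumption, networks of size polynomial in $k$ in which $2^{\Omega(\sqrt{k})}$ paths are needed to come within a factor $o(\sqrt{k}/\log k)$ of the optimum.
\end{abstract}

\section{Introduction}

When a link of a transportation or communication network fails, everything routed through that link is lost. A planner who expects failures should therefore judge a routing by what remains of it in the worst case. The {\rflow} problem is the simplest model of this task: any $k$ links may fail, and flow cannot be rerouted afterwards.

Exact solutions are known to be hard to compute, so it is natural to ask for approximate ones. In this paper we determine the complexity of approximation for a wide range of factors, which includes all constants. We begin with the formal setting and a summary of earlier results.

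\paragraph{Problem definition}
An instance consists of a directed graph $G=(V,E)$, possibly with parallel arcs, a source $s$, a sink $t$, capacities $u\in\mathbb{Z}_+^E$ encoded in binary, and an integer $k\le |E|$. We write $\mathcal{P}$ for the set of $s$-$t$-paths and $\mathcal{S}$ for the set of $k$-element subsets of $E$. A \emph{flow} is a vector $x\in\mathbb{R}_+^{\mathcal{P}}$ with $\sum_{P:e\in P}x(P)\le u(e)$ for all $e\in E$. Let
\[
\val_S(x):=\sum_{P\in\mathcal{P}:\,P\cap S=\emptyset}x(P)
\qquad\text{and}\qquad
\robustval(x):=\min_{S\in\mathcal{S}}\val_S(x).
\]
The problem is to maximize the \emph{robust value} $\robustval(x)$, and we denote the maximum by $\OPT$.

We express approximation by a promise problem. For a function $\rho\colon\mathbb{N}\to(1,\infty)$, the input of $\gap(\rho)$ is an instance together with a positive integer $\tau$, and the task is to distinguish $\OPT\ge\rho(k)\tau$ from $\OPT\le\tau$. Any algorithm that approximates $\OPT$ within a factor smaller than $\rho(k)$ solves $\gap(\rho)$. Throughout, $[n]:=\{1,\dots,n\}$ and logarithms are to base $2$.

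\paragraph{Related work}
Aneja, Chandrasekaran, and Nair~\cite{ACN} introduced the problem and solved the case $k=1$ in polynomial time. Disser and Matuschke~\cite{DM} found an error in a hardness proof for $k=2$~\cite{DC}. Their main theorem states that {\rflow} is strongly $\NP$-hard when $k$ is part of the input, even for networks with polynomially many paths, and they extended it to networks with two capacity values. Matuschke~\cite{Mat} then proved that the problem is $\NP$-complete for each fixed $k\ge2$, that it is $\mathrm{P}^{\NP[\log]}$-hard in general, and that its integral version is $\Sigma_2^P$-hard. These hardness results concern exact solutions.

Bertsimas, Nasrabadi, and Orlin~\cite{BNO} showed that a linear program from~\cite{BNS} approximates $\OPT$ within a factor of $1+\lfloor k/2\rfloor\lceil k/2\rceil/(k+1)$. They also showed that $\OPT$ is the value of path-based \emph{randomized network interdiction}, in which the adversary moves first and announces a distribution on $\mathcal{S}$. Disser and Matuschke~\cite{DM} asked whether the factor can be reduced to a constant.

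Our proofs borrow from several sources. Matuschke~\cite{Mat} embeds a fractional covering problem, namely fractional coloring, into the paths of a network and uses auxiliary flows to constrain the adversary. We follow this general plan, with different gadgets that preserve a large gap. Our covering problem comes from the proof of $\mathrm{IP}=\PSPACE$ by Shamir~\cite{Sha} and Shen~\cite{She}. The idea of checking that protocol in a single round, by comparing answers given at different depths, goes back to work on refereed games by Feige and Kilian~\cite{FK} and on no-signaling provers by Ito, Kobayashi, and Matsumoto~\cite{IKM}. Our upper bound uses parallel algorithms for positive linear programs, as did Fortnow et al.~\cite{FIKU} for succinct zero-sum games and Ito~\cite{Ito} for no-signaling provers.

\paragraph{Results and structure of this paper}
Section~\ref{sec:background} recalls two known tools and shows that {\rflow} can be approximated in polynomial space. Section~\ref{sec:cover} prepares a covering problem in a form that can be embedded into a network.

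Section~\ref{sec:main} contains the main result: $\gap(\rho)$ is $\PSPACE$-complete for all $\rho$ between $1+k^{-O(1)}$ and $\sqrt{k}/(500\log k)$, even with two capacity values. In particular, the optimal value has a polynomial-time constant-factor approximation if and only if $\mathrm{P}=\PSPACE$. No oracle from the polynomial hierarchy suffices for such an approximation unless the hierarchy equals $\PSPACE$. By~\cite{BNO}, the same holds for randomized network interdiction. We also derive an exponential lower bound on the number of paths in approximately optimal flows, and we show that both a large capacity and a large number of paths are necessary for the hardness result, unless the hierarchy collapses.

Section~\ref{sec:integral} extends the hardness result to integral flows.

\section{Background}\label{sec:background}

\subsection{Approximation in polynomial space}

We use the following result of Young, in the form stated by Ito~\cite{Ito}.

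\begin{theorem}[\cite{You}]\label{thm:young}
There is a parallel algorithm that, given nonnegative matrices $A,C$, nonnegative vectors $b,d$, and $\varepsilon>0$, either correctly reports that the system $Ax\le b$, $Cx\ge d$, $x\ge0$ is infeasible or finds $x\ge0$ with $Ax\le(1+\varepsilon)b$ and $Cx\ge d$. Its parallel time is polynomial in $1/\varepsilon$ and the logarithms of the dimensions of $A$ and $C$. Its total work is polynomial in $1/\varepsilon$ and these dimensions.
\end{theorem}

\begin{lemma}\label{lem:upper}
If $\rho(k)\ge1+k^{-c}$ for a constant $c$ and all large $k$, then $\gap(\rho)$ is in $\PSPACE$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $1+2\varepsilon\le\rho(k)$ and $1/\varepsilon$ polynomial in $k$. Consider the system in $x\ge0$ that consists of the capacity constraints and the inequalities $\val_S(x)\ge(1+2\varepsilon)\tau$ for $S\in\mathcal{S}$. It is feasible if $\OPT\ge\rho(k)\tau$. Conversely, if the algorithm of Theorem~\ref{thm:young} returns a vector $x$, then $x/(1+\varepsilon)$ is a flow of robust value greater than $\tau$. So the algorithm solves $\gap(\rho)$.

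The system has $2^{O(|E|)}$ rows and columns, and each entry can be computed in polynomial space. The parallel time is therefore polynomial in the input size. As in~\cite{Ito}, the claim follows from Borodin's theorem~\cite{Bor} that parallel time can be simulated by space with polynomial overhead.
\end{proof}

\subsection{Arithmetization of quantified formulas}\label{sec:arith}

It is $\PSPACE$-complete to decide the truth of a formula $\Phi=Q_1y_1\cdots Q_ny_n\,\varphi$, where $Q_i\in\{\exists,\forall\}$ and $\varphi$ is in 3-CNF. By adding unused variables, we may assume that $\varphi$ has at most $n$ clauses and that $n$ exceeds any given constant.

We recall Shen's arithmetization~\cite{She}. Put $d:=3n$ and $J:=n(n+1)$, choose a prime $q$ with $2dJ\le q\le4dJ$, and let $\F$ be the field with $q$ elements. We define polynomials $f_J,f_{J-1},\dots,f_0$ in $n$ variables over $\F$. The first one, $f_J$, is the product of the polynomials of degree at most $3$ that represent the clauses of $\varphi$. For $j<J$, the polynomial $f_j$ is obtained from $f_{j+1}$ by an operation on one coordinate $i_j$. Writing $\xi[c]$ for the point $\xi\in\F^n$ with this coordinate replaced by $c$, it has the form
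\[
f_j(\xi)=\op_{j,\xi}\bigl(f_{j+1}(\xi[0]),\,f_{j+1}(\xi[1])\bigr).
\]
Here $\op_{j,\xi}(v_0,v_1)$ is $v_0v_1$ for a universal quantifier, $1-(1-v_0)(1-v_1)$ for an existential quantifier, and $(1-\xi_{i_j})v_0+\xi_{i_j}v_1$ for a linearization. The quantifiers are processed from the inside out, and all $n$ coordinates are linearized before each of them.

Every $f_j$ has degree at most $d$ in each variable, and $f_J$ can be evaluated in polynomial time. The polynomial $f_0$ is the constant $1$ if $\Phi$ is true and the constant $0$ otherwise.

\section{Fractional covers of branching programs}\label{sec:cover}

A \emph{program} is an acyclic directed graph with a source, which has no entering arcs, and a sink, which has no leaving arcs. Some of its arcs carry a label. By a \emph{path of a program} we always mean a source-sink path. Programs are composed in series or in parallel by identifying terminals in the usual way.

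In this section, the labels are literals of Boolean variables. An assignment \emph{satisfies} a path if it makes all labels on the path true. A \emph{cover} gives nonnegative weights to the paths so that every assignment satisfies paths of total weight at least $1$. A program is \emph{$Y$-evasive} if there is a distribution on assignments under which every path is satisfied with probability at most $1/Y$.

\begin{lemma}\label{lem:cover}
There are a polynomial $N$ and a polynomial-time algorithm that, given $\Phi$ and positive integers $g,h$ in unary, computes a program $B$ and an integer $X\ge2^h$ with the following properties.
\begin{enumerate}
\item $B$ has at most $gN(n)+2h$ arcs, and both literals of each of its variables occur as labels.
\item If $\Phi$ is true, then $B$ has a cover of total weight at most $X$.
\item If $\Phi$ is false, then $B$ is $2^gX$-evasive.
\end{enumerate}
\end{lemma}

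\begin{proof}
We first define a set system with a small gap. We then encode it by a program and amplify the gap.

\medskip\noindent\emph{The set system.}
A \emph{claim} is a triple $(j,\xi,v)$ with $0\le j\le J$, $\xi\in\F^n$, and $v\in\F$. It is \emph{correct} if $f_j(\xi)=v$. Each claim has $q-d$ numbered copies, which we call \emph{items}. The following sets of items are called \emph{tests}.
\begin{itemize}
\item[(a)] For each $\xi$, the set of all copies of $(0,\xi,1)$.
\item[(b)] For each $\xi$, the set of all copies of $(J,\xi,f_J(\xi))$.
\item[(c)] For each $j<J$, each $\xi$, each $i\in[q-d]$, and each univariate polynomial $\pi$ over $\F$ of degree at most $d$, the set consisting of all copies of the \emph{head claim} $(j,\xi,\op_{j,\xi}(\pi(0),\pi(1)))$ and the $i$th copy of every claim $(j+1,\xi[c],v)$ with $c\in\F$ and $v\ne\pi(c)$.
\end{itemize}
A test has at most $q^2$ items. A test of type (c) is \emph{honest} if $\pi$ is the polynomial $c\mapsto f_{j+1}(\xi[c])$. In an honest test, the head claim is correct and all other claims are incorrect.

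Suppose that $\Phi$ is true. Give weight $1/(q-d)$ to each copy of each correct claim, for a total of $(J+1)q^n$. Tests of types (a) and (b) and honest tests contain all copies of a correct claim. In any other test, $\pi(c)\ne f_{j+1}(\xi[c])$ for at least $q-d$ values of $c$, and each such $c$ contributes one copy of a correct claim. So every test contains items of total weight at least $1$.

Suppose that $\Phi$ is false. Give weight $1$ to each test of type (a) or (b), and weight $1/q$ to the honest test of each triple $(j,\xi,i)$. The total weight is
\[
\Bigl(2+J\,\frac{q-d}{q}\Bigr)q^n\ \ge\ \bigl(J+\tfrac32\bigr)q^n .
\]
We check that the tests containing a given copy of a claim $(j,\xi,v)$ have total weight at most $1$. Only tests of positive weight need to be counted. If the claim is correct, the copy lies in $q-d$ honest tests when $j<J$, and in one test of type (b) when $j=J$. It lies in no test of type (a), since $f_0=0$. If the claim is incorrect and $j=0$, the copy lies in at most one test, which has type (a). If the claim is incorrect and $j>0$, the copy lies in $q$ honest tests, one for each point of a line through $\xi$. Hence there is a distribution on tests under which every item occurs with probability at most $1/((J+\frac32)q^n)$.

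\medskip\noindent\emph{The program.}
Name the items by bit strings of a common polynomial length. Introduce $q^2$ \emph{slots}, each consisting of a flag variable and variables for one name. The condition that the flagged slots list exactly the items of some test is an $\NP$ predicate. By the Cook--Levin theorem, we can construct a CNF formula $\Psi$, with additional variables, such that an assignment to the slots extends to a satisfying assignment of $\Psi$ if and only if this condition holds. The number $\kappa$ of clauses of $\Psi$ is polynomial in $n$. As $n$ is large, $\kappa\le q^{n+2}/4$.

Let $B_0$ be the parallel composition of the following branches.
\begin{itemize}
\item For each slot, take an arc labeled with its flag. Append in series, for each name variable $y$ of the slot, two parallel arcs labeled $y$ and $\neg y$.
\item For each clause of $\Psi$, take a path labeled with the negations of its literals.
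\item For each variable $y$, take a path of two arcs labeled $y$ and $\neg y$. These paths are never satisfied and only ensure that all literals occur.
\end{itemize}
The number of arcs of $B_0$ is at most $N(n)$ for some polynomial $N$.

If $\Phi$ is true, then for each slot and item give the weight of the item to the path that spells its name in this slot, and give weight $1$ to every clause path. An assignment that violates $\Psi$ satisfies a clause path. Any other assignment lists a test and so satisfies slot paths of weight at least $1$. This is a cover of weight
\[
X_0:=(J+1)q^{n+2}+\kappa\ \le\ \bigl(J+\tfrac54\bigr)q^{n+2}.
\]

If $\Phi$ is false, draw a test from the above distribution and put its items into distinct slots uniformly at random. Flag exactly these slots and extend to a satisfying assignment of $\Psi$. A path can be satisfied only if it spells an item of the test in the slot that this item received. Thus $B_0$ is $Y_0$-evasive for $Y_0:=(J+\frac32)q^{n+2}$, and $Y_0/X_0\ge1+1/(4J+5)$.

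\medskip\noindent\emph{Amplification.}
Consider a series composition of programs on disjoint sets of variables. The product of covers is a cover, and its weight is the product of their weights. Likewise, product distributions show that the evasiveness parameters multiply.

Let $B$ be the series composition of $(4J+5)g$ copies of $B_0$ and $h$ \emph{padding programs}, all on disjoint variables. A padding program consists of two parallel arcs labeled $y$ and $\neg y$. It has a cover of weight $2$ and is $2$-evasive. Since $(Y_0/X_0)^{4J+5}\ge2$, the lemma holds with $X:=2^hX_0^{(4J+5)g}$.
\end{proof}

\section{Approximating robust flows with many failing arcs}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $c$ be a constant, and suppose that
\[
1+k^{-c}\ \le\ \rho(k)\ \le\ \frac{\sqrt{k}}{500\log k}
\]
for all large $k$. Then $\gap(\rho)$ is $\PSPACE$-complete, even for instances in which every arc has capacity $1$ or $M$, for a single integer $M$ given in the input.
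\end{theorem}

\begin{proof}
By Lemma~\ref{lem:upper}, it remains to prove hardness. Let $\Phi$ be a formula as in Section~\ref{sec:arith}.

We first describe the idea. The network has $k+1$ arc-disjoint connections between two nodes $a$ and $b$, and the adversary has to block nearly all of them. Half of them run through \emph{switches}. A switch can be blocked at its front, which turns it off, or at its rear, which turns it on. There is a switch for each literal of the program $B$ from Lemma~\ref{lem:cover}, and a copy of $B$ leads from $s$ to $a$ through the fronts of these switches. This poses the covering problem to the planner.

The adversary must be kept from turning off both literals of a variable. For this purpose we let a polynomial amount of flow bypass $B$ and leave through the rears of the two switches. The planner could use this bypass against a proper assignment, too. We therefore guard the main exit from $b$ by auxiliary switches. Turning on a few random ones destroys any given exit path with high probability, but many are needed to destroy all exit paths, and each of them costs the adversary one unit of flow.

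\medskip\noindent\emph{Parameters.}
For a power of two $\omega\ge2$, put
\[
\ell:=5\log\omega,\qquad r:=\ell\omega,\qquad R:=r/5.
\]
Choose the smallest $\omega\ge n$ for which
\begin{equation}\label{eq:param}
24r^3\le2^{\ell}\qquad\text{and}\qquad 2\ell^2N(n)\le r.
\end{equation}
These conditions say that $24\ell^3\le\omega^2$ and $2\ell N(n)\le\omega$. So $\omega$ is polynomial in $n$, and $\omega>50$. Apply Lemma~\ref{lem:cover} with $g:=2\ell^2$ and $h:=2r$. We obtain an integer $X\ge2^{2r}$ and a program $B$ with at most $5r$ arcs, and hence at most $5r$ variables. The set $Z$ of \emph{switches} consists of the literals of $B$ and the numbers in $[2r]$.

\medskip\noindent\emph{Threshold programs.}
For $j\in\{\ell,r\}$, we define a program $\Theta_j$ with labels in $[2r]$. Its nodes are the pairs $(z,i)$ with $0\le z\le2r$ and $0\le i\le j$. Its source is $(0,0)$ and its sink is $(2r,j)$. For each $z\in[2r]$ it has unlabeled arcs from $(z-1,i)$ to $(z,i)$ for $0\le i\le j$, and arcs with label $z$ from $(z-1,i-1)$ to $(z,i)$ for $1\le i\le j$. Each label occurs on exactly $j$ arcs, and each path carries exactly $j$ distinct labels. Moreover:
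\begin{quote}
$(*)$\quad For every $A\subseteq[2r]$ with $|A|\ge j$, there are $|A|-j+1$ paths of $\Theta_j$ that have all their labels in $A$ and pairwise share no labeled arc.
\end{quote}
Indeed, sort $A$ and take one path for each run of $j$ consecutive elements. Two such paths read a common label at different values of $i$.

\medskip\noindent\emph{The network.}
The \emph{front program} leads from $s$ to a node $a$. It consists of one unlabeled arc, followed by the parallel composition of $B$ and $\Theta_\ell$. The \emph{rear program} leads from a node $b$ to $t$. It starts with the parallel composition of $\Theta_r$ and, for each variable $y$ of $B$, a path of two arcs labeled $y$ and $\neg y$. It ends with one unlabeled arc.

For a literal $z$, let $w_z$ be $r$ times the number of arcs of $B$ with label $z$. For $z\in[2r]$, let $w_z:=r$. Thus $w_z\ge r$ for all $z\in Z$. Define
\[
m:=\sum_{z\in Z}w_z,\qquad k:=2m-1,\qquad M:=2^{\ell^2}mr^3X.
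\]
We obtain $G$ from the two programs in four steps; see Figure~\ref{fig:network}.
\begin{enumerate}
\item Replace each arc by parallel copies. Unlabeled arcs and arcs of $B$ get $r$ copies. Labeled arcs of $\Theta_\ell$ get $\omega$ copies, and labeled arcs of $\Theta_r$ get one. The arc of the rear program that is labeled with the literal $z$ gets $w_z$ copies.
\item Subdivide each copy of a labeled arc into three arcs. If the label is $z$, the middle arc is called a \emph{front gate} or a \emph{rear gate} of $z$, according to its program. Every switch $z$ has exactly $w_z$ gates of each kind.
\item Add a node $v_z$ for each $z\in Z$. For each front gate $(p,p')$ of $z$, add the arcs $(a,p)$ and $(p',v_z)$. For each rear gate $(p,p')$ of $z$, add the arcs $(v_z,p)$ and $(p',b)$. Add $m$ parallel arcs $(a,b)$, called \emph{bridges}. All arcs so far have capacity $M$.
\item Add the following \emph{unit arcs}, of capacity $1$: $2m+10mr^3$ arcs $(s,a)$, $2m$ arcs $(b,t)$, and one \emph{toll arc} $(v_z,t)$ for each $z\in[2r]$.
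\end{enumerate}
The construction takes polynomial time. A \emph{front route} is an $s$-$a$-path in $G$ that follows a path of the front program, using one copy of each of its arcs. A \emph{rear route} is a $b$-$t$-path obtained in the same way from the rear program. A route inherits the labels of the path that it follows.

\begin{figure}[t]
\centering
\begin{tikzpicture}[font=\scriptsize,>=stealth,thick,
  big/.style={draw,circle,minimum size=1.7em,inner sep=0pt},
  dot/.style={fill,circle,inner sep=1.3pt}]
\node[big] (s) at (0,0) {$s$};
\node[big] (a) at (4.8,0) {$a$};
\node[big] (b) at (7.2,0) {$b$};
\node[big] (t) at (12,0) {$t$};
\node[big] (v) at (6,1.9) {$v_z$};
\draw[dotted] (1,1.1) rectangle (4.2,2.6);
\draw[dotted] (7.8,1.1) rectangle (11,2.6);
\node at (2.6,2.35) {front program};
\node at (9.4,2.35) {rear program};
\node[dot] (p1) at (2.1,1.6) {};
\node[dot] (p2) at (3.2,1.6) {};
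\node[dot] (p3) at (8.8,1.6) {};
\node[dot] (p4) at (9.9,1.6) {};
\draw[->] (p1) -- node[above] {gate} (p2);
\draw[->] (p3) -- node[above] {gate} (p4);
\draw[->] (a) to[bend left=20] (p1);
\draw[->] (p2) -- (v);
\draw[->] (v) -- (p3);
\draw[->] (p4) to[bend left=20] (b);
\draw[->,double] (s) -- (1,1.3);
\draw[->,double] (4.2,1.3) -- (a);
\draw[->,double] (b) -- (7.8,1.3);
\draw[->,double] (11,1.3) -- (t);
\draw[->,double] (a) -- node[below] {bridges} (b);
\draw[->,dashed] (s) -- (a);
\draw[->,dashed] (b) -- (t);
\draw[->,dashed,rounded corners=8pt] (v) -- (6,3) --
  node[above] {toll arc, if $z\in[2r]$} (12,3) -- (t);
\end{tikzpicture}
\caption{The network, with one front gate and one rear gate of a switch $z$. Dashed lines stand for unit arcs. All other arcs have capacity $M$.}
\label{fig:network}
\end{figure}

The next two lemmas bound the optimal value in the two cases.

\begin{lemma}\label{lem:no}
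If $\Phi$ is false, then $\OPT\le\ell+3$.
\end{lemma}

\begin{proof}
Make three independent random choices: an assignment $\sigma$ from the distribution showing that $B$ is $2^gX$-evasive, a uniformly random set $T\subseteq[2r]$ of size $\ell-1$, and a uniformly random bridge. Call a switch \emph{on} if it is a true literal of $\sigma$ or belongs to $T$, and \emph{off} otherwise. Let $S$ consist of the other $m-1$ bridges, all rear gates of the switches that are on, and all front gates of the switches that are off. Then $|S|=k$. We fix a flow $x$ and bound the expectation of $\val_S(x)$.

A path through $v_z$ reaches this node through a front gate of $z$, and it continues through a rear gate of $z$ or through a toll arc. If it avoids $S$, then $z$ is on and the path uses a toll arc, so $z\in T$. The surviving paths that visit some node $v_z$ therefore carry at most $\ell-1$ units of flow in total.

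Once the nodes $v_z$ are deleted, the bridges are the only arcs between the front and the rear of the network. Every other path thus uses exactly one bridge, which survives with probability $1/m$. Since the path visits $a$ and $b$ only once, its part before the bridge is a unit arc or a front route, and its part after the bridge is a unit arc or a rear route. This leaves three classes of paths.
\begin{enumerate}
\item \emph{Paths ending with a unit arc.} They carry at most $2m$ units, so they contribute at most $2$ to the expectation.

\item \emph{Paths starting with a unit arc and ending with a rear route.} A rear route with labels $y$ and $\neg y$ always meets $S$. A rear route through $\Theta_r$ avoids $S$ only if $T$ misses its $r$ labels, which has probability at most $2^{-(\ell-1)}$. By~\eqref{eq:param}, the contribution is at most
\[
(2m+10mr^3)\cdot\frac1m\cdot2^{1-\ell}\ \le\ 24r^3\,2^{-\ell}\ \le\ 1.
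\]

\item \emph{Paths starting with a front route and ending with a rear route.} They carry at most $rM$ units, because the first arc of the front program has $r$ copies. A front route through $\Theta_\ell$ has $\ell>|T|$ distinct labels and always meets $S$. A front route through $B$ avoids $S$ only if $\sigma$ satisfies the underlying path of $B$. The contribution is at most
\[
rM\cdot\frac1m\cdot\frac{1}{2^{2\ell^2}X}\ =\ r^4\,2^{-\ell^2}\ \le\ 1.
\]
\end{enumerate}
Hence $\robustval(x)\le\mathbb{E}[\val_S(x)]\le\ell+3$.
\end{proof}

In the other case we have to deal with all sets $S\in\mathcal{S}$, including those that do not correspond to a setting of the switches.

\begin{lemma}\label{lem:yes}
If $\Phi$ is true, then $\OPT\ge r/25$.
\end{lemma}

\begin{proof}
We construct five flows $x_1,\dots,x_5$ such that every $S\in\mathcal{S}$ satisfies $\val_S(x_i)\ge R$ for some $i$. Their average then has robust value at least $R/5=r/25$.

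\medskip\noindent\emph{The flows $x_1$ and $x_2$.}
Each front gate $(p,p')$ of $z$ defines a \emph{front segment} $s$-$a$-$p$-$p'$-$v_z$. Each rear gate $(p,p')$ of $z$ defines a \emph{rear segment} $v_z$-$p$-$p'$-$b$-$t$. Each bridge defines a \emph{bridge segment} $s$-$a$-$b$-$t$. We give every segment its own unit arcs, so that all segments are pairwise arc-disjoint. This leaves $10mr^3$ unit arcs $(s,a)$ unused, and we call them \emph{spare}.

The flow $x_1$ sends one unit along each bridge segment. For each switch $z$, it also sends $1/w_z$ units along each of the $w_z^2$ concatenations of a front segment and a rear segment of $z$. The flow $x_2$ sends, for each $z\in[2r]$, $1/r$ units along each front segment of $z$ followed by the toll arc of $z$. Both flows put at most one unit on every arc.

\medskip\noindent\emph{Cables.}
A \emph{front cable} is a set of $2R$ pairwise arc-disjoint front routes, and a \emph{rear cable} is defined likewise. We fix the following cables.
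\begin{itemize}
\item For each path $P$ of $B$, a front cable $\mathcal{F}_P$ whose routes follow $P$.
\item For each variable $y$ of $B$, a rear cable $\mathcal{R}_y$ whose routes have the labels $y$ and $\neg y$.
\item For each $T\subseteq[2r]$ with $|T|>2\ell$, a front cable $\mathcal{F}_T$ with all labels in $T$.
\item For each $T\subseteq[2r]$ with $|T|<3R$, a rear cable $\mathcal{R}_T$ with all labels in $[2r]\setminus T$.
\end{itemize}
These cables exist. Unlabeled arcs have $r\ge2R$ copies, so only labeled arcs need attention. For the first two kinds, these also have at least $r$ copies. For $\mathcal{F}_T$, property~$(*)$ gives at least $\ell$ paths of $\Theta_\ell$. Each of them yields $\omega$ routes, and $\ell\omega\ge2R$. For $\mathcal{R}_T$, property~$(*)$ gives $r-|T|+1>2R$ paths of $\Theta_r$.

We also fix $2m=k+1$ pairwise arc-disjoint $a$-$b$-paths, called \emph{crossings}. They are the $m$ bridges and, for each $z$, the $w_z$ paths through $v_z$ obtained by pairing the front gates of $z$ with its rear gates. A concatenation of routes and a crossing may repeat nodes. When we send flow along such an $s$-$t$-walk, we mean that it is sent along a fixed $s$-$t$-path contained in the walk. If the walk avoids $S$, then so does the path.

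\medskip\noindent\emph{The flows $x_3$, $x_4$, and $x_5$.}
For each crossing, each variable $y$, and each route in $\mathcal{R}_y$, reserve $2R$ spare unit arcs. This needs at most $2m\cdot5r\cdot(2R)^2\le10mr^3$ arcs. The flow $x_3$ sends one unit along each reserved arc, followed by its crossing and its route. It is feasible because $10mr^3\le M$.

For a front cable $\mathcal{F}$ and a rear cable $\mathcal{R}$, let $x[\mathcal{F},\mathcal{R}]$ send $R$ units along every concatenation of a route in $\mathcal{F}$, a crossing, and a route in $\mathcal{R}$. It uses no unit arcs and sends $8mR^3\le mr^3$ units in total. Let $\mu$ be a cover of $B$ of weight at most $X$. Noting that $2\ell<3R$, we define
\[
x_4:=\sum_{T:\,2\ell<|T|<3R}x[\mathcal{F}_T,\mathcal{R}_T],
\qquad
x_5:=\sum_{T:\,|T|\le2\ell}\ \sum_{P}\mu(P)\,x[\mathcal{F}_P,\mathcal{R}_T],
\]
where $T$ ranges over subsets of $[2r]$ and $P$ over the paths of $B$. The sum for $x_4$ has at most $2^{2r}\le X$ terms. The sum for $x_5$ involves at most $(2r+1)^{2\ell}\le2^{\ell^2}$ sets $T$, by~\eqref{eq:param}. So each of $x_4$ and $x_5$ sends at most $M$ units in total and is feasible.

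\medskip\noindent\emph{The structure of a failure set.}
Let $S\in\mathcal{S}$ satisfy $\val_S(x_1)<R$ and $\val_S(x_2)<R$. Let $\alpha_z$ and $\beta_z$ be the numbers of front and rear segments of $z$ that meet $S$. Let $\gamma$ be the number of bridge segments that meet $S$, and let $\eta$ be the number of arcs of $S$ that lie on no segment. As the segments are disjoint, $\gamma+\eta+\sum_z(\alpha_z+\beta_z)\le2m-1$. Therefore
\begin{equation}\label{eq:x1}
R\ >\ \val_S(x_1)\ =\ m-\gamma+\sum_{z\in Z}\frac{(w_z-\alpha_z)(w_z-\beta_z)}{w_z}\ >\ \eta+\sum_{z\in Z}\frac{\alpha_z\beta_z}{w_z}.
\end{equation}
If both $\alpha_z$ and $\beta_z$ were smaller than $w_z/2$, then $z$ alone would contribute more than $w_z/4>R$ to $\val_S(x_1)$. Thus $\max\{\alpha_z,\beta_z\}\ge w_z/2$ for every $z$, and~\eqref{eq:x1} gives
\begin{equation}\label{eq:stray}
\eta<R\qquad\text{and}\qquad\eta+\sum_{z\in Z}\min\{\alpha_z,\beta_z\}<2R.
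\end{equation}

Call $z$ \emph{on} if $\alpha_z\le\beta_z$ and \emph{off} otherwise. Call a front cable \emph{good} if all its labels are on, and a rear cable \emph{good} if all its labels are off. The only arcs of a route that lie on segments are its gates. By~\eqref{eq:stray}, a good cable contains fewer than $2R$ arcs of $S$, so one of its routes avoids $S$. One of the $k+1$ crossings avoids $S$ as well. In particular,
\begin{equation}\label{eq:good}
\val_S(x[\mathcal{F},\mathcal{R}])\ge R\qquad\text{whenever $\mathcal{F}$ and $\mathcal{R}$ are good.}
\end{equation}

Let $T$ be the set of switches in $[2r]$ that are on. At most $\eta$ toll arcs belong to $S$, so~\eqref{eq:stray} yields
\[
R\ >\ \val_S(x_2)\ \ge\ \sum_{z\in T}\Bigl(1-\frac{\alpha_z}{r}\Bigr)-\eta\ >\ |T|-2R.
\]
Hence $|T|<3R$, and the cable $\mathcal{R}_T$ is defined and good. At least one of the following cases applies.
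\begin{enumerate}
\item Both literals of some variable $y$ are off. Then $\mathcal{R}_y$ is good. Choose a route in $\mathcal{R}_y$ and a crossing that avoid $S$. At most $\eta<R$ of the $2R$ spare arcs reserved for them belong to $S$, so $\val_S(x_3)\ge R$.
\item We have $|T|>2\ell$. Then $\mathcal{F}_T$ is good, and $\val_S(x_4)\ge R$ by~\eqref{eq:good}.
\item Every variable has a literal that is on, and $|T|\le2\ell$. Choose an assignment $\sigma$ whose true literals are all on. Then $\mathcal{F}_P$ is good for every path $P$ satisfied by $\sigma$. These paths have $\mu$-weight at least $1$, so $\val_S(x_5)\ge R$ by~\eqref{eq:good}.
\end{enumerate}
This proves Lemma~\ref{lem:yes}.
\end{proof}

It remains to compare the two bounds. Since $B$ has at most $5r$ arcs, we have $2r^2\le m\le7r^2$, and thus $\omega^2\le k\le16r^2$. It follows that $r\ge\sqrt{k}/4$ and $\ell\le\frac52\log k$. With $\tau:=\ell+3\le2\ell$ we obtain
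\begin{equation}\label{eq:ratio}
\frac{r/25}{\tau}\ \ge\ \frac{\omega}{50}\ =\ \frac{r}{50\ell}\ \ge\ \frac{\sqrt{k}}{500\log k}.
\end{equation}
The last term is at least $\rho(k)$, because $k\ge n$ is large. So $\OPT\ge\rho(k)\tau$ if $\Phi$ is true, and $\OPT\le\tau$ if $\Phi$ is false. Theorem~\ref{thm:main} follows.
\end{proof}

\paragraph{Flows with few paths}
The same networks show that good flows can require exponentially many paths. For algorithms that list the paths of their solution, this answers the question of~\cite{DM} negatively without any complexity assumption.

\begin{corollary}
For infinitely many $k$ there is an instance of encoding length polynomial in $k$, with $\OPT>0$, in which every flow $x$ that uses fewer than $2^{\sqrt{k}/2}$ paths satisfies
\[
\robustval(x)\le\frac{500\log k}{\sqrt{k}}\,\OPT.
\]
\end{corollary}

\begin{proof}
Apply the construction to a true formula, so that $\OPT\ge r/25$. Every path of $B$ prescribes the values of the $2r$ variables of the padding programs. The flow $x$ uses fewer than $2^{\sqrt{k}/2}\le2^{2r}$ paths. Hence some assignment $\sigma$ satisfies none of the paths of $B$ that underlie a front route used by $x$. Repeat the proof of Lemma~\ref{lem:no} with this fixed $\sigma$. The third class of paths now contributes nothing, and the other estimates hold for every assignment. Thus $\robustval(x)\le\tau$, and~\eqref{eq:ratio} gives the claim.
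\end{proof}

\paragraph{Small capacities and small path sets}
The $\NP$-hardness results of~\cite{DM} hold for networks with polynomially many paths, and for capacities that are polynomially bounded or lie in $\{1,\infty\}$. None of these restrictions can be added to Theorem~\ref{thm:main} unless $\PSPACE=\Sigma_2^P$. The second part of the following statement uses the sampling argument of Lipton and Young~\cite{LY}.

\begin{theorem}
Let $\rho>1$ be a rational constant. On instances with polynomially many $s$-$t$-paths, $\gap(\rho)$ is in $\mathrm{coNP}$. On instances in which every capacity is infinite or encoded in unary, it is in $\Sigma_2^P$.
\end{theorem}

\begin{proof}
We have $\OPT<\rho\tau$ if and only if no flow satisfies $\val_S(x)\ge\rho\tau$ for all $S\in\mathcal{S}$. By Helly's theorem, this is witnessed by at most $|\mathcal{P}|+1$ sets $S$. Such a witness can be checked by listing the paths and solving a linear program, which proves the first claim.

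For the second claim, let $U$ be the sum of the finite capacities. Paths that consist of infinite arcs can carry any amount of flow at no cost to the other paths. So we need only consider the sets $S$ that meet all of these paths, a property that is easy to check, and the flow on the remaining paths, which totals at most $U$.

Suppose that such a flow $x$ has $\val_S(x)\ge\rho\tau$ for all these $S$, and let $\delta:=(\rho-1)/3$. In each of $L$ independent trials, select path $P$ with probability $x(P)/U$, or no path with the remaining probability, and add $U/L$ units to the selected path. Hoeffding's inequality and a union bound show that some $L=O(U^2|E|)$ suffices for all arc loads and all values $\val_S$ to be preserved within $\delta$, with positive probability. Since capacities are integers, dividing by $1+\delta$ then gives a feasible flow. It uses at most $L$ paths, and at least $(\rho\tau-\delta)/(1+\delta)>\tau$ units survive each of the sets $S$. If $\OPT\le\tau$, no such flow exists. It therefore suffices to guess the flow and to verify it for all $S$.
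\end{proof}

\section{Integral robust flows}\label{sec:integral}

In {\irflow}, the flow on every path must be an integer. This problem is $\NP$-hard to approximate within any constant factor below $3/2$, already for $k=2$~\cite{DM}, and it is $\Sigma_2^P$-hard to solve exactly~\cite{Mat}. For unbounded $k$, our reduction raises both the factor and the complexity class.

\begin{corollary}
For $\rho$ as in Theorem~\ref{thm:main}, the version of $\gap(\rho)$ for {\irflow} is $\PSPACE$-hard, even with two capacity values.
\end{corollary}

\begin{proof}
Take the instance from the proof of Theorem~\ref{thm:main}, with fractional optimum $\OPT$, and multiply all capacities by $\Gamma:=2^{|E|}\ge|\mathcal{P}|$. Rounding down an optimal fractional flow loses at most $\Gamma$ units. So the integral optimum lies between $\Gamma(\OPT-1)$ and $\Gamma\,\OPT$. If $\Phi$ is false, it is at most $\Gamma\tau$. If $\Phi$ is true, it is at least $\Gamma(r/25-1)\ge\Gamma\tau\omega/50$, because $(\ell-3)\omega\ge50$. The claim follows from~\eqref{eq:ratio}.
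\end{proof}

\section{Conclusion}

We have shown that approximating {\rflow} is $\PSPACE$-complete for all factors from $1+k^{-O(1)}$ up to order $\sqrt{k}/\log k$. This does not reach the factor of about $k/4$ that is achievable in polynomial time~\cite{BNO}, and we do not know whether $\PSPACE$-hardness persists up to $k^{1-\varepsilon}$. In our reduction, the square root comes from the program $\Theta_r$, which has $2r^2$ gates and must withstand $\Omega(r)$ failures. It would be interesting to know whether the problem drops into the polynomial hierarchy once a factor of $k^{1/2+\varepsilon}$ is allowed. Our networks also contain directed cycles, and we leave open whether Theorem~\ref{thm:main} holds for acyclic networks.

\end{document}
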